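\documentclass[leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\kb}{\bar\kappa}
\newcommand{\I}{\mathcal I}
\newcommand{\dN}{\,d\mathcal N}
\newcommand{\X}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}
\title{The instability of Anti-de Sitter spacetime in the smooth topology\\ for the Einstein--massless Vlasov system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the AdS instability conjecture in the $C^\infty$ topology for the spherically symmetric Einstein--massless Vlasov system with a reflecting boundary condition at conformal infinity. For every small $\eps>0$, we construct smooth characteristic initial data of mass comparable to $\eps$, supported in a fixed compact subset of phase space and of size $\eps|\log\eps|^{C_k}$ in every $C^k$ norm, whose development forms a trapped sphere within time $O(\eps^{-1}|\log\eps|^{10})$. Collapse was previously known for data which are small in a low regularity, scale invariant norm. The instability is driven by a parametric resonance: two self-gravitating shells impose an exponentially growing blue-shift on a reflected light ray, and this compresses a faint train of beams placed next to the ray until it collapses.
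\end{abstract}

\tableofcontents

\section{Introduction}

The simplest solution of the vacuum Einstein equations with cosmological constant $\Lambda<0$ is Anti-de~Sitter spacetime. Its conformal infinity $\I$ is timelike, so that its perturbations are governed by an initial-boundary value problem \cite{F}. When a \emph{reflecting} condition is imposed on $\I$, no energy can escape, and Dafermos and Holzegel \cite{DH} conjectured that arbitrarily small perturbations can then evolve into black holes. Bizo\'n and Rostworowski \cite{BR} observed this behaviour numerically for a spherically symmetric scalar field. Their data are \emph{smooth} profiles of small amplitude. The evolution itself carries energy from the AdS scale to very small scales, in a time inversely proportional to the mass.

The first proofs of instability are due to Moschidis. He treated the Einstein--null dust system with an inner mirror \cite{M3} and then, using the well-posedness theory of \cite{M1}, the spherically symmetric \emph{Einstein--massless Vlasov} system \cite{M2}. The data of \cite{M2} consist of beams whose widths tend to zero, and they are small in a scale invariant norm with just enough regularity for Cauchy stability to hold. This leaves open the possibility that AdS is stable under perturbations which are small together with their derivatives. Kehle and Moschidis \cite{KM} recently obtained Sobolev norm inflation for a quasilinear wave equation on a fixed Schwarzschild--AdS background. In \cite[\S1.4.1]{KM}, they record as an open problem, for any matter model, the construction of weakly turbulent perturbations of AdS which are small in a high regularity class.

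In this paper, we solve this problem for massless Vlasov matter, and we follow the solutions up to the formation of a trapped sphere.

\subsection{Statement of the main result}

We fix $\Lambda=-3$ and consider the system
\begin{equation}\label{EV}
Ric_{\mu\nu}-\tfrac12Rg_{\mu\nu}+\Lambda g_{\mu\nu}=8\pi T_{\mu\nu}[f],\qquad \mathcal L^{(g)}f=0
\end{equation}
in $3+1$ dimensions, where $f\ge0$ is a distribution on the future directed null vectors and $\mathcal L^{(g)}$ is the geodesic spray. As in \cite{M1}, spherically symmetric data are given on the future light cone of a point of the axis, and $f$ is constant along null geodesics reflected off $\I$.

\begin{thm}\label{thm:intro}
There exist smooth, spherically symmetric, asymptotically AdS initial data $\mathcal D_\eps$ for \eqref{EV}, $0<\eps<\eps_0$, of total mass comparable to $\eps$, with the following properties.
\begin{itemize}
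\item \textbf{Smallness in $C^\infty$.} The Vlasov field is supported in a compact subset of phase space which does not depend on $\eps$. For every $k$, the $C^k$ distance of $\mathcal D_\eps$ from the AdS data is $O(\eps|\log\eps|^{C_k})$.
\item \textbf{Collapse.} The maximal future development of $\mathcal D_\eps$ with the reflecting boundary condition contains a trapped sphere. It lies on an ingoing light cone which leaves $\I$ at a time $t\le4\eps^{-1}|\log\eps|^{10}$.
\end{itemize}
\end{thm}

The precise statement is Theorem \ref{thm:main}. By \cite[Lemma B.1]{M1}, these developments have a future complete conformal infinity, so they contain black holes in the usual sense.

\begin{rem*}
The condition on the support matters, since a rescaling of the momenta makes any unweighted norm of $f$ small without changing the metric. The time of collapse agrees, up to a logarithmic factor, with the time scale of \cite{BR}. We have not optimised the powers of $|\log\eps|$. We make no claim about generic data.
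\end{rem*}

\subsection{The mechanism and its relation to earlier work}

The data consist of two \emph{shells}, which carry almost all of the mass, and a train of extremely faint, nearly radial \emph{beams}.

\medskip\noindent\emph{The amplifier.} The radial motion of every null geodesic of AdS has period $\pi$. Averaging over this period gives a Hamiltonian system in the slow time $s=\eps t/\pi$, whose interaction kernel can be computed in closed form. We find a periodic motion of two shells, one of them skimming the boundary, for which the return map of radial light rays has a hyperbolic attracting orbit. Everything which travels near the corresponding \emph{target ray} is compressed and blue-shifted exponentially in $s$. This is a gravitational version of the resonance in a cavity with an oscillating wall; see, for example, \cite{LP}. Averaged equations for scalar fields in AdS were introduced in \cite{BBGLL,CEV}, and pairs of infinitely thin fluid shells were studied numerically in \cite{BCR}.

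\medskip\noindent\emph{Coherence of the shells.} Smooth shells have a positive thickness $w$, and each derivative of the data costs a factor $w^{-1}$. Gronwall's inequality would keep them coherent only for $s\lesssim|\log w|$, which is too short to repay this cost. We show that each shell is held together by its own gravity for a time which is a power of $w^{-1}$. The question resembles that of the localisation of concentrated vortices \cite{MP,BM}. Our proof rests on a special property of the kernel: the shape of its singularity is the same at all points, up to a scalar factor and an area preserving linear map.

\medskip\noindent\emph{The cascade.} The beams are placed at geometrically decreasing distances from the target ray, and each beam blue-shifts all the narrower ones. Both this exchange of energy and the use of a hierarchy of beams come from \cite{M3,M2}; see also the heuristics of \cite{DFLY}. Here, the amplifier lets us give the beams an amplitude much smaller than any power of their widths. For a suitable value of this amplitude, almost all of the interaction between the narrowest beams takes place after the last reflection, and the last beam forms a trapped sphere before it reaches the axis.

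\medskip
The proof does not use the instability theorem of \cite{M2}. It relies only on the existence and continuation results of \cite{M1} recalled in Proposition \ref{prop:WP}.

\subsection{Outline of the paper}

\begin{itemize}
\item In Section \ref{sec:eq}, we will write the equations in double null and in Bondi coordinates.
\item In Section \ref{sec:avg}, we will construct the resonant pair of shells for the averaged dynamics.
\item In Section \ref{sec:data}, we will define the data, which depend on one free amplitude, and state the main theorem.
\item In Section \ref{sec:apriori}, we will control the solution for as long as the beams remain weak.
\item In Sections \ref{sec:amp} and \ref{sec:trap}, we will choose the amplitude and exhibit the trapped sphere.
\item In Appendix \ref{app}, we will compute the interaction kernel.
\end{itemize}

\section{The Einstein--massless Vlasov system in spherical symmetry}\label{sec:eq}

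\subsection{Double null coordinates}

Let $g=-\Omega^2dudv+r^2g_{\mathbb S^2}$, with axis $\{u=v\}$ and $\I=\{v=u+\pi\}$. We write $m$ for the \emph{renormalised} Hawking mass and set
\begin{gather*}
h\doteq1+r^2-\frac{2m}r=-\frac{4\partial_ur\,\partial_vr}{\Omega^2},\qquad
\kappa\doteq\frac{\Omega^2}{-4\partial_ur},\qquad \kb\doteq\frac{\Omega^2}{4\partial_vr},\\
x\doteq\arctan r,\qquad \phi(x)\doteq\frac{\cos^3x}{\sin x},\qquad A\doteq h\cos^2x=1-2m\phi .
\end{gather*}
Then $dx=A(\kappa\,dv-\kb\,du)$, and $\kappa=\kb$ on the axis and on $\I$. A sphere with $\partial_ur<0$ is trapped if $h<0$. Until Section \ref{sec:trap}, we work in regions where $\partial_ur<0<\partial_vr$.

A \emph{particle} is a null geodesic in the support of the Vlasov field, continued through its reflections. If $l$ is its angular momentum, its energy $E$ splits as
\[
E=E_-+E_+,\qquad E_-\doteq-\partial_ur\,p^u,\qquad E_+\doteq\partial_vr\,p^v,\qquad E_-E_+=\frac{Al^2}{4\sin^2x}.
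\]
We call it \emph{ingoing} when $E_-\ge E_+$ and \emph{outgoing} when $E_+\ge E_-$. Reflection interchanges $E_-$ and $E_+$. We normalise $f$ to be $8\pi^2$ times the function $\bar f$ of \cite{M1}. The conserved number of particles is then
\[
d\mathcal N=2\kappa f\,dE_-\,l\,dl\,dv\ \text{ on }\{u=const\},\qquad
d\mathcal N=2\kb f\,dE_+\,l\,dl\,du\ \text{ on }\{v=const\}.
\]
In terms of the densities
\[
\varrho_\pm\doteq\frac4{rh}\iint fE_\pm\,dE_\pm\,l\,dl,\qquad \varrho_0\doteq\frac4{rh}\iint fE_+\,dE_-\,l\,dl,
\]
the equations of \cite[\S2.4]{M1} give
\begin{equation}\label{constraints}
\begin{aligned}
\partial_u\log\kappa&=-\kb\varrho_+,&\qquad \partial_um&=-\tfrac12rh\kb(\varrho_++\varrho_0),\\
\partial_v\log\kb&=\kappa\varrho_-,& \partial_vm&=\tfrac12rh\kappa(\varrho_-+\varrho_0).
\end{aligned}
\end{equation}
Along a particle, $E_-\kappa\,dv=E_+\kb\,du$ and $d\log(\Omega^2p^u)=\partial_v\log(\Omega^2/r^2)\,dv$, and likewise with $u,v$ interchanged. Since $\Omega^2p^u=4\kappa E_-$ and $\Omega^2=4h\kappa\kb$, it follows that
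\begin{equation}\label{geod}
\begin{aligned}
d\log E_-&=\varrho_+\kb\,du-\Big(\varrho_0+\frac2r\Big(1-\frac{3m}r\Big)\Big)\kappa\,dv,\\
d\log E_+&=-\varrho_-\kappa\,dv+\Big(\varrho_0+\frac2r\Big(1-\frac{3m}r\Big)\Big)\kb\,du,
\end{aligned}
\end{equation}
and hence
\begin{equation}\label{dE}
dE=E_-\varrho_+\kb\,du-E_+\varrho_-\kappa\,dv .
\end{equation}

For $\theta\in(0,\pi)$, the \emph{ray} $\theta$ is the broken null curve with ingoing legs $\{v=\theta+n\pi\}$ and outgoing legs $\{u=\theta+n\pi\}$, $n\ge0$. We assign to it $(E_-,E_+)=(1/\kappa,0)$ on the ingoing legs and $(0,1/\kb)$ on the outgoing ones. Its energy $E$ is continuous and, by \eqref{constraints}, also satisfies \eqref{dE}.

Our Vlasov field will be a sum of solutions $f^{(i)}$ of the Vlasov equation, with densities $\varrho^{(i)}_\pm,\varrho^{(i)}_0$. The form $\varrho_+^{(i)}\kb\,du-\varrho_0^{(i)}\kappa\,dv$ is the particle flux of $f^{(i)}$ weighted by $2E_+/(rh)$. Differentiating this weight with \eqref{constraints}--\eqref{geod}, and doing the same for $2E_-/(rh)$, we find
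\begin{equation}\label{cons}
\begin{aligned}
\partial_v(\kb\varrho_+^{(i)})+\partial_u(\kappa\varrho_0^{(i)})&=\kappa\kb\Big[\varrho_+^{(i)}\Big(\varrho_0-\frac{1+3r^2}r\Big)+\varrho_0^{(i)}\Big(\frac{3h}r-\varrho_+\Big)\Big],\\
\partial_u(\kappa\varrho_-^{(i)})+\partial_v(\kb\varrho_0^{(i)})&=-\kappa\kb\Big[\varrho_-^{(i)}\Big(\varrho_0-\frac{1+3r^2}r\Big)+\varrho_0^{(i)}\Big(\frac{3h}r-\varrho_-\Big)\Big].
\end{aligned}
\end{equation}

\subsection{Bondi coordinates}

Define the boundary time $t=t(u)$ by $dt=2\kb|_\I\,du$, $t(0)=0$, and set $e^\psi\doteq\kb/\kb|_\I$. Then
\[
g=\frac1{\cos^2x}\big(-Ae^{2\psi}dt^2-2e^\psi dt\,dx+\sin^2x\,g_{\mathbb S^2}\big).
\]
With $p\doteq-p_x=2E_-/A$, we have $d\mathcal N=f\,dx\,dp\,l\,dl$ on $\{t=const\}$ and
\begin{equation}\label{bondi}
\begin{gathered}
E=E_0-m\phi p,\qquad E_0\doteq\frac p2+\frac{l^2}{2p\sin^2x},\\
m(t,x)=\int_{x'<x}E'\dN',\qquad \psi(t,x)=-\int_{x'>x}p'\phi(x')\dN'.
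\end{gathered}
\end{equation}
Primes refer to the particle over which we integrate. The particles move according to
\begin{equation}\label{ham}
\frac{dx}{dt}=-\partial_pH,\qquad\frac{dp}{dt}=\partial_xH,\qquad H\doteq-p_t=e^\psi E,
\end{equation}
and are reflected by $p\mapsto l^2/p$ at $x=\pi/2$. Ingoing rays satisfy $dx/dt=-\frac12Ae^\psi$.

\subsection{Initial data and their developments}

Let $F(x,p,l)\ge0$ be smooth and compactly supported in $(0,\frac\pi2)\times(0,\infty)^2$. With $f=F$, the relations \eqref{bondi} determine $\psi$ and, through a linear ordinary differential equation, $m$. We assume that $A>0$. Choose $v\in[0,\pi]$ with $dv$ proportional to $e^{-\psi}dx$, and put $\Omega^2=4(\partial_vr)^2/(1+r^2)$. This gives an asymptotically AdS, gauge normalised data set on $\{u=0\}$ in the sense of \cite[\S3.2]{M1}. It is supported away from the axis, from $\I$ and from $l=0$, so by \cite[Lemma 3.3]{M1} it is smoothly compatible after a change of gauge. We will use the following facts.

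\begin{prop}[Moschidis \cite{M1}]\label{prop:WP}\leavevmode
\begin{enumerate}
\item[(i)] These data have a unique maximal smooth future development with the reflecting boundary condition. It contains the strip $\{0\le u<U,\ u<v<u+\pi\}$ for some $U>0$ (Theorem 4.1 and Corollary 4.2 there).
\item[(ii)] If it contains such a strip, on which $\inf h>0$ and $2m/r$ is below a certain absolute constant, then it contains a strictly larger strip (Corollary 5.1 there).
\item[(iii)] Away from $r=0,\infty$, the characteristic problem with smooth data of bounded momentum support on two intersecting null segments is locally uniquely solvable. If $\partial_ur<0$ on these segments, a solution on the rectangle they span, minus its future vertex, extends smoothly to that vertex provided $r$, $1/r$ and $m$ are bounded above (Propositions 4.2 and 5.1 there).
\end{enumerate}
\end{prop}

We relabel the rays so that $v=2x$ on $\{u=0\}$, keeping the axis and $\I$ in place. This change of coordinates is smooth except where $u$ or $v$ lies in $\pi\mathbb Z$, and it preserves the forms $\kappa\,dv$ and $\kb\,du$.

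\section{The averaged dynamics and a resonant pair of shells}\label{sec:avg}

\subsection{The interaction kernel}

To a state $(t,x,p,l)$ we associate
\[
\eta\doteq\frac{E_0}l,\qquad\omega\doteq1-\frac p{E_0},\qquad\tau\doteq t+x-\arctan(\omega\tan x)\in\mathbb R/\pi\mathbb Z .
\]
We write $z=(\tau,\eta)$, $\beta\doteq\sqrt{1-\eta^{-2}}$ and $\sigma\doteq\eta\beta$. For $\eta>1$, the variables $z$ are smooth up to $x=\pi/2$ and unchanged by reflection, and $dx\,dp=l\,d\tau\,d\eta$. They are constant along the \emph{free} trajectories, that is, those of AdS. With $T=t+x$, these are
\begin{equation}\label{free}
\cos x=\beta|\cos(T-\tau)|,\qquad \frac{dx}{dT}=\omega,\qquad1-\omega^2=\frac1{\eta^2\sin^2x}.
\end{equation}
By \eqref{bondi}, to first order in $f$ we have $H=E_0-\int K\dN'$, where
\begin{equation}\label{K}
K\doteq K_1\one_{x<x'}+K_2\one_{x>x'},\qquad K_1\doteq E_0p'\phi(x'),\qquad K_2\doteq E_0'p\,\phi(x).
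\end{equation}
For two free trajectories with parameters $z,z'$, we define
\[
G(z,z')\doteq\frac1{ll'}\int_0^\pi K\,dt .
\]
When the first trajectory is the ingoing radial ray $t+2x=\tau$, we set instead $V(\tau-\tau',\eta')\doteq(E_0l')^{-1}\int K\,dt$, integrating from $\I$ to the axis.

\begin{lem}\label{lem:kernel}
Let $W_0(\beta)\doteq4(\artanh\beta-\beta)$ and $S(y)\doteq\sin^4y$.
\begin{enumerate}
\item[(i)] $G$ is symmetric, locally Lipschitz, smooth for $z\ne z'$, and invariant under a common translation of $\tau,\tau'$. On the diagonal it equals $G_0(\eta)\doteq\eta^2W_0(\beta)$, and $\frac12G_0'=\eta W_0+2\sigma$.
\item[(ii)] For small $\xi=(\xi^\tau,\xi^\eta)=z-z'$ and $\bar\eta=\frac12(\eta+\eta')$,
\[
G=G_0(\bar\eta)-Q(\xi;\bar\eta)+\mathcal R(\xi;\bar\eta),\qquad|\partial_\xi^\alpha\partial_{\bar\eta}^k\mathcal R|\lesssim|\xi|^{2-|\alpha|},
\]
where
\[
Q(\xi;\eta)\doteq\sigma^2q(\xi^\eta/\sigma,\sigma\xi^\tau),\qquad q(X,Y)\doteq\frac{2X^2+Y^2}{\sqrt{X^2+Y^2}} .
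\]
\item[(iii)] As $\beta'\to0$, with $\Theta(\eta)\doteq\eta(3-\beta^2)/(2\beta)$,
\[
G=\eta\eta'W_0(\beta')-\beta'^4\,\Theta(\eta)S(\tau-\tau')+O(\beta'^6),
\]
the remainder being a smooth function of $z$ and $\beta'e^{i\tau'}$.
\item[(iv)] $V$ is positive and
\[
V(y,\eta)=\eta W_0(\beta)-4\eta\beta^4\int_0^y\frac{\sin^3\bar y\cos\bar y}{(1-\beta^2\cos^2\bar y)^2}\,d\bar y .
\]
Moreover, $-l'\partial_yV(\tau-\tau',\eta')=[2E'_+\phi]_{in}-[2E'_-\phi]_{out}$. The brackets are evaluated where the trajectory $z'$ crosses an ingoing and an outgoing leg of the ray.
\end{enumerate}
\end{lem}

The proof is given in Appendix \ref{app}.

\subsection{Two shells and an attracting ray}

Let $J\nabla\doteq(\partial_\eta,-\partial_\tau)$, and let $\nabla_1,\nabla_2$ act on the two arguments of $G$. We will see in Section \ref{sec:apriori} that two thin shells of weights $\nu_1,\nu_2$ and a radial ray of phase $\tau$ obey, approximately,
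\begin{equation}\label{ode}
\begin{gathered}
\dot z_i=\tfrac12\nu_iJ\nabla G_0(\eta_i)+\nu_{i'}J\nabla_1G(z_i,z_{i'}),\qquad\{i,i'\}=\{1,2\},\\
\dot\tau=\mathcal V\doteq\sum_i\nu_iV(\tau-\tau_i,\eta_i).
\end{gathered}
\end{equation}
The dot denotes $d/ds$. This system conserves
\[
\mathcal P\doteq\nu_1\eta_1+\nu_2\eta_2,\qquad\mathcal H\doteq\tfrac12\nu_1^2G_0(\eta_1)+\tfrac12\nu_2^2G_0(\eta_2)+\nu_1\nu_2G(z_1,z_2).
\]
We set $\vartheta\doteq\tau_1-\tau_2$ and $y\doteq\tau_1-\tau$. At fixed $\vartheta$, the Jacobian of $(\eta_1,\eta_2)\mapsto(\mathcal H,\mathcal P)$ is $\nu_1\nu_2\dot\vartheta$.

\begin{prop}\label{prop:orbit}
There exist $\nu_1,\nu_2,s_0>0$ and a solution of \eqref{ode} with $\eta_1>\eta_2>1$ and $\dot\vartheta>0$ such that $\eta_1,\eta_2$ are $s_0$-periodic, both $\vartheta$ and $y$ increase by $\pi$ in each period, and
\begin{equation}\label{attr}
\int_0^{s_0}\partial_\tau\mathcal V\,ds<0 .
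\end{equation}
\end{prop}

\begin{proof}
We start with $\beta_1=\beta$, $\beta_2=\beta_*$, $\vartheta=\pi/4$ and $y=0$, and we take $\nu_1=1$, $\nu_2=c/(2\beta_*)$. Here $\beta$ is small and will be fixed at the end, $c>0$ is a parameter, and $\beta_*\to0$. Put
\[
\delta\doteq\nu_2\beta_*^4,\qquad\Delta(y,\eta)\doteq\tfrac12G_0'(\eta)-V(y,\eta).
\]
By Lemma \ref{lem:kernel}, $2\sigma\le\Delta<\frac12G_0'$. The same lemma gives $\dot\eta_2=O(\beta_2^4)$, so that $\beta_2=\beta_*(1+O(\beta_*^2))$ and $\dot\tau_2=c+O(\beta_*)$ on bounded time intervals. The term $\nu_2\eta_2W_0(\beta_2)$ is common to $\dot\tau_1$ and $\dot\tau$, and cancels in $\dot y$. Hence
\begin{equation}\label{red}
\begin{aligned}
\dot y&=\Delta(y,\eta_1)+\delta\big[S(\vartheta-y)-\Theta'S(\vartheta)\big]+o(\delta),&\quad\dot\eta_1&=\delta\,\Theta S'(\vartheta)+o(\delta),\\
\partial_\tau\mathcal V&=\partial_y\Delta(y,\eta_1)-\delta S'(\vartheta-y)+o(\delta),&\dot\vartheta&=\tfrac12G_0'(\eta_1)-c+o(1).
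\end{aligned}
\end{equation}

In the limit $\beta_*=0$, the variable $y$ reaches $\pi$ at time $\int_0^\pi dy/\Delta$. The increase of $\vartheta$ in this time is strictly decreasing in $c$, and equals $\pi$ for
\[
c=c_0\doteq\tfrac12G_0'-\pi\Big(\int_0^\pi\frac{dy}\Delta\Big)^{-1}>0 .
\]
By the intermediate value theorem, for small $\beta_*$ there is a $c=c_0+o(1)$ for which $y$ and $\vartheta$ increase by $\pi$ in the same time $s_0$. At fixed $\vartheta$ and $\mathcal P$, the derivative of $\mathcal H$ in $\eta_1$ is $\dot\vartheta$. This is positive throughout the range $|\eta_1-\eta_1(0)|=O(\delta)$. Thus $\eta_1$ and $\eta_2$ also return to their initial values.

It remains to verify \eqref{attr}. Let $M\doteq\log(\Delta/2\sigma)$, and let $\langle\cdot\rangle$ denote the average over a period. Inserting \eqref{red} into $\langle\dot M\rangle=0$ expresses $\langle\partial_y\Delta\rangle$ through terms of order $\delta$, and gives
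\[
\langle\partial_\tau\mathcal V\rangle=-\delta\Big\langle S'(\vartheta-y)+\partial_yM\big[S(\vartheta-y)-\Theta'S(\vartheta)\big]+\partial_\eta M\,\Theta S'(\vartheta)\Big\rangle+o(\delta).
\]
The average on the right can be taken along the limiting orbit $\beta_*=0$. As $\beta\to0$, on that orbit $\dot y=2\sigma(1+O(\beta^3))$ and $\vartheta-y=\frac\pi4+O(\beta^3)$, while
\[
\partial_yM=\tfrac12\beta^3S'(y)+O(\beta^5),\quad\partial_\eta M=\tfrac32\beta S(y)+O(\beta^3),\quad\beta\Theta\to\tfrac32,\quad\beta^3\Theta'\to-\tfrac32 .
\]
Since $S=\frac38-\frac12\cos2y+\frac18\cos4y$, the average tends to
\[
S'(\tfrac\pi4)+\frac1\pi\int_0^\pi\Big(\tfrac34S'(y)S(y+\tfrac\pi4)+\tfrac94S(y)S'(y+\tfrac\pi4)\Big)dy=1+\tfrac3{16}-\tfrac9{16}=\tfrac58 .
\]
We therefore fix first $\beta$ and then $\beta_*$ sufficiently small.
\end{proof}

This solution is fixed from now on. After a common translation of the phases, we may assume that $\tau_1(0)$, $\tau_2(0)$ and $\theta_*\doteq\tau(0)$ lie in $(0,\pi)$. The ray $\theta_*$ is the \emph{target ray}. The constants $c,C>0$ and those implicit in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on this solution and on the cut-off $\chi$ below, but on no other parameter. We always take $\eps$ sufficiently small.

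\section{The initial data family and the main theorem}\label{sec:data}

We introduce the parameters
\[
L\doteq|\log\eps|,\quad w\doteq L^{-60},\quad N\doteq\lfloor L^7\rfloor,\quad n_*\doteq\lfloor L^{10}/\eps\rfloor,\quad\rho\doteq\eps^{10},\quad d_j\doteq\rho^j,\quad l_j\doteq\rho d_j .
\]
For an amplitude $a\in[0,e^{-L^9}]$, we set
\[
a_j\doteq ae^{-j/L^3}\quad(1\le j\le N),\qquad a_{N+1}\doteq L^3a_N .
\]
Fix a non-zero $\chi\in C_c^\infty((1,2))$ with $0\le\chi\le1$. The initial Vlasov field is $F=\sum_{j=0}^{N+1}F^{(j)}$, where
\begin{align*}
F^{(0)}&\doteq c_\chi\,\eps w^{-2}\chi(l)\sum_{i=1,2}\nu_i\,\chi\Big(\frac{\tau-\tau_i(0)}w\Big)\chi\Big(\frac{\eta-\eta_i(0)}w\Big),\\
F^{(j)}&\doteq a_jl_j^{-2}\,\chi\Big(\frac{\theta_*-2x}{d_j}\Big)\chi(p)\,\chi\Big(\frac l{l_j}\Big),\qquad1\le j\le N+1 .
\end{align*}
The two terms of $F^{(0)}$ are the \emph{shells}. We choose the constant $c_\chi$ so that the measure $d\nu\doteq\eps^{-1}l\dN$ gives them the weights $\nu_1,\nu_2$. The field $F^{(j)}$ is the $j$-th \emph{beam}, and it has $\int\dN\approx a_jd_j$. We write $f^{(j)}$ for the evolution of $F^{(j)}$ in the spacetime generated by $F$.

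\begin{thm}\label{thm:main}
Let $\eps$ be sufficiently small.
\begin{enumerate}
\item[(i)] For every $a\in[0,e^{-L^9}]$, the function $F$ is supported in a fixed compact subset of $(0,\frac\pi2)\times(0,\infty)\times[0,\infty)$, the total mass is $\approx\eps$, and for every $k$
\[
\|F\|_{C^k}+\|m|_{t=0}\|_{C^k}+\|\psi|_{t=0}\|_{C^k}\le C_k\,\eps L^{60(k+2)} .
\]
\item[(ii)] For some $a\in[0,e^{-L^9}]$, the maximal future development contains a trapped sphere. It lies on an ingoing cone which leaves $\I$ at a time $t\le4L^{10}/\eps$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of (i)]
At $t=0$, we have $x=\pi/2$ only if $\tau\in\pi\mathbb Z$, which gives the claim on the support. Clearly $\|F^{(0)}\|_{C^k}\le C_k\eps w^{-k-2}$. The beams have disjoint supports, and their $C^k$ norms are at most $C_kL^3a\,l_{N+1}^{-k-2}\le\exp(-L^9+C_k'L^8)$. The remaining statements, and the bound $A=1-O(\eps)$, follow from \eqref{bondi}.
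\end{proof}

\begin{rem*}
The same bounds hold when $F$ is differentiated in Cartesian momentum variables, since each derivative of the $j$-th beam still costs only $Cl_j^{-1}$.
\end{rem*}

The rest of the paper is devoted to (ii).

\section{A priori estimates}\label{sec:apriori}

\subsection{The blue-shift along the target ray}

For $1\le j\le N+1$, let $\theta_j\doteq\theta_*-4d_j$, and let $\theta_{N+2}\doteq\theta_*$. Set
\begin{gather*}
I_j\doteq[\theta_j,\theta_{j+1}],\qquad J_j\doteq[\theta_*-3d_j,\theta_*-\tfrac12d_j]\subset I_j,\\
u_\flat\doteq\theta_*+(n_*-1)\pi,\qquad u_\dagger\doteq\theta_*+n_*\pi-\tfrac14d_N .
\end{gather*}
A \emph{$j$-curve} is a particle of the $j$-th beam or a ray $\theta\in I_j$.

We decompose the blue-shift of the target ray according to its sources. Integrating over its ingoing and outgoing legs up to retarded time $u$, we define
\begin{gather*}
\Gamma_1(u)\doteq\int_{in}\varrho^{(0)}_+\kb\,du-\int_{out}\varrho^{(0)}_-\kappa\,dv,\qquad\gamma_j(u)\doteq\int_{in}\varrho_+^{(j)}\kb\,du,\\
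\Gamma_j\doteq\Gamma_1+\sum_{1\le i<j}\gamma_i,\qquad k_j\doteq e^{-\Gamma_j},\qquad\mu_j\doteq a_je^{2\Gamma_j}.
\end{gather*}
Thus $k_j$ is the expected compression factor of the $j$-th beam, and $\mu_j$ the expected ratio of its mass to its width. We also put $\mu_0\doteq\eps w^{-2}$ and
\[
\mu_j[n]\doteq\mu_j(\theta_j+n\pi),\qquad\gamma_j[n]\doteq\gamma_j(\theta_*+n\pi-\tfrac14d_j),\qquad\gamma_j[-1]\doteq0 .
\]
Let $\X(U)$ be the supremum of $\mu_j(u)+\gamma_j(u)$ over $u\le U$ and $1\le j\le N+1$, \emph{where for $j=N+1$ only $u\le u_\flat$ is allowed}. The function $\Gamma_1$ can only jump downwards, so $\X$ is continuous.

\begin{prop}\label{prop:apriori}
Let $U\le u_\dagger$. Assume that the development contains the strip $\{u<U\}$ and that $\X\le L^{-2}$ there. Then it contains a larger strip, and the following hold for $u\le U$.
\begin{enumerate}
\item[(a)] $0\le m\lesssim L^{-2}x$.
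\item[(b)] The values of $\eta$ on the shells stay within $o(1)$ of the ranges of $\eta_1,\eta_2$. Moreover, $t(u)=(1+O(\eps))u+O(1)$ and
\[
\Gamma_1(u')-\Gamma_1(u)\ge c\,\eps(u'-u)-C\qquad(u\le u'\le U).
\]
\item[(c)] Along every $j$-curve, $\log(E/E|_{u=0})=\Gamma_j(u)+O(L^{-1})$.
\item[(d)] For a particle of the $j$-th beam, $v$ (when it is ingoing) and $u$ (when it is outgoing) lie within $\eps d_j$ of its initial value of $v$, modulo $\pi$.
\item[(e)] $\gamma_j[n]-\gamma_j[n-1]\approx\mu_j[n]$.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section. We make the following \emph{bootstrap assumptions}:
\begin{itemize}
\item $A\ge\frac12$ and $\Gamma_1\ge-L$.
\item On the shells, $\eta$ lies in a fixed compact subinterval of $(1,\infty)$ containing the ranges of $\eta_1,\eta_2$ in its interior.
\item Along every $j$-curve, $|\log(E/E|_{u=0})-\Gamma_j(u)|\le1$.
\item Ingoing particles of the $j$-th beam have $v\in J_j+\pi\mathbb Z$, and outgoing ones have $u\in J_j+\pi\mathbb Z$.
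\end{itemize}
They hold initially, and they are strictly improved by (a)--(d). The jumps of $\Gamma_1$ are $O(\mu_0)$, by \eqref{dens} below. It therefore suffices to prove (a)--(e) under these assumptions. The extension statement then follows from (a) and Proposition \ref{prop:WP}(ii).

\subsection{First consequences of the bootstrap assumptions}

\emph{Geometry near the target ray.} By hypothesis, $\frac12k_j\le k_{j+1}\le k_j$ and $k_1d_1\le\eps^9$. Also $\mu_j\le L^{-2}$, except that for $u>u_\flat$ we only have $\mu_{N+1}=L^3e^{2\gamma_N}\mu_N\lesssim L$. The assumption on rays says that
\begin{equation}\label{kap}
\kappa\approx k_j(u)\ \text{ for }v\in I_j+\pi\mathbb Z,\qquad\kb\approx k_j(u)\ \text{ for }u\in I_j+\pi\mathbb Z .
\end{equation}
\emph{When discussing the $n$-th passage near the axis, we subtract $n\pi$ from $u$ and $v$.} From $x=\int_u^vA\kappa\,dv$ we get
\begin{equation}\label{xb}
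\begin{aligned}
x&\approx k_j(v-u)&&\text{for }u\in I_j,\ v\le\theta_*,\\
x&\gtrsim k_j(v-\theta_j)&&\text{for }u\le\theta_j,\ v\in I_j .
\end{aligned}
\end{equation}
For the first line, note that at least half of $[u,v]$ lies in $I_j\cup I_{j+1}$. In the same way, $\frac\pi2-x\lesssim\eps^9$ in the \emph{corner} where $u+\pi$ and $v$ both lie in $[\theta_1,\theta_*]$.

\medskip\noindent\emph{Densities.} The shells stay in a fixed compact part of phase space, on which $x\ge x_0>0$. On the $j$-th beam we have $f\le a_jl_j^{-2}$, $l\approx l_j$ and $E\approx1/k_j$. Consequently
\begin{equation}\label{dens}
\varrho^{(j)}_\pm+\varrho^{(j)}_0\lesssim\mu_j\phi\qquad(0\le j\le N+1).
\end{equation}
At most two beams are present at any point. By \eqref{dens}, the shells contribute $O(\mu_0)$ to \eqref{dE}, divided by $E$, on each leg of a ray. Hence $|\Gamma_j|\le L^C$.

Let $\Xi\doteq E_+/E_-$. A particle of the $j$-th beam satisfies
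\begin{equation}\label{shell}
\sin x\approx l_jk_j\,(\Xi^{1/2}+\Xi^{-1/2}).
\end{equation}
Define the \emph{central zone} $\mathcal Z_j\doteq\{u,v\in I_j\}$. It contains no matter other than the $j$-th beam, and $\Gamma_j$ is constant for $\theta_j\le u<\theta_*$. Outside its central zones, the beam has $x\gtrsim k_jd_j$ by \eqref{xb}, and so
\begin{equation}\label{radial}
\min(\Xi,\Xi^{-1})\lesssim\rho^2 .
\end{equation}
There, its ingoing particles contribute only $O(\rho^2\mu_j\phi)$ to $\varrho_+$, and its outgoing particles only $O(\rho^2\mu_j\phi)$ to $\varrho_-$.

For $u>u_\flat$, the last beam is ingoing and lies in $\{x\gtrsim k_Nd_N\}$, because $u\le u_\dagger$. Setting $\varrho^*\doteq\varrho_-^{(N+1)}\one_{u>u_\flat}$, we obtain
\begin{equation}\label{last}
\varrho_++\varrho_--\varrho^*\lesssim L^{-2}\phi,\qquad\int\varrho^*\kappa\,dv\lesssim L\rho\quad\text{along any causal curve}.
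\end{equation}

\medskip\noindent\emph{Proof of (a).} Integrate the equation for $\partial_vm$ using \eqref{dens}. For $u>u_\flat$ the last beam contributes $O(Lk_{N+1}d_{N+1})=O(L\rho x)$. All other contributions are $O(L^{-2}x)$.

\medskip\noindent\emph{Proof of (e).} Every particle of the $j$-th beam crosses the $n$-th ingoing leg of the target ray exactly once. It does so with $u\in J_j$, $E_+\approx1/k_j$ and $rh\approx k_jd_j$. Thus
\[
\gamma_j[n]-\gamma_j[n-1]=\int\frac{2E_+}{rh}\dN\approx\frac{a_jd_j}{k_j^2d_j}=\mu_j[n].
\]

\medskip\noindent\emph{The mass of the beams.} On a cone $\{u=const\}$, the ingoing particles of the $j$-th beam have total energy $O(\mu_jk_jd_j)$. At most one beam has outgoing particles there. By \eqref{shell}, their total energy is $\lesssim\mu_j\int_{x\gtrsim l_jk_j}(l_jk_j/x)^2dx\lesssim\mu_jl_jk_j$. Hence
\begin{equation}\label{beammass}
\int_{\text{beams}}E\dN\le\eps^8 .
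\end{equation}

\subsection{Averaging}

Let $s\doteq\eps t/\pi$. On the diagonal, we adopt the convention $\nabla_1G=\nabla_2G=\frac12\nabla G_0$ and $\nabla Q=0$.

\begin{lem}\label{lem:avg}
To each shell particle one can associate, for $t\ge\pi$, a Lipschitz path $\bar z(s)$ with $\bar z-z=O(\eps)$ and
\begin{equation}\label{pseudo}
\frac{d\bar z}{ds}=\int J\nabla_1G(\bar z,\bar z')\,d\nu'+O(\mu_0).
\end{equation}
Here and below, $d\nu'$ is integrated over the shells. Furthermore, let $t_n\doteq t(\theta_*+n\pi)$ and $\tau^n\doteq t_n-n\pi$. Then $\tau^0=\theta_*+O(\eps)$ and, with $\bar z'$ evaluated at time $t_n$,
\begin{align}
\tau^n-\tau^{n-1}&=\eps\int V(\tau^n-\bar\tau',\bar\eta')\,d\nu'+O(\eps\mu_0),\label{raymap}\\
\Gamma_1(\theta_*+n\pi)-\Gamma_1(\theta_*+(n-1)\pi)&=-\eps\int\partial_yV(\tau^n-\bar\tau',\bar\eta')\,d\nu'+O(\eps\mu_0).\label{raygain}
\end{align}
\end{lem}

\begin{proof}
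In $\{x\ge x_0\}$, the beams contribute $O(\eps^8)$ to $m$ and $\psi$, by \eqref{beammass}. They contribute $O(L)$ to $\partial_xm$ and $\partial_x\psi$, but only in the strips where $u$ or $v$ lies in $[\theta_1,\theta_*]+\pi\mathbb Z$. Along a shell particle, $dt\approx\kb\,du\approx\kappa\,dv$, so it crosses such a strip in time $O(\eps^9)$. The beams therefore cause errors $O(\eps^8)$ per unit time in what follows, and we omit them. The shells contribute $O(\eps)$ to $m,\psi$ and $O(\mu_0)$ to $\partial_xm,\partial_x\psi$.

Let $Z$ be $\tau$ or $\eta$, and write $\{Z,K\}=\partial_pZ\,\partial_xK-\partial_xZ\,\partial_pK$. By \eqref{bondi} and \eqref{ham},
\[
\frac{dZ}{dt}=-\int\{Z,K\}\dN'+O(\eps\mu_0).
\]
The bracket contains the term $\partial_pZ\,(K_2-K_1)\,\delta(x-x')$. At $x=x'$, we have
\[
K_2-K_1=-e^{-\psi}pp'\phi(x)\,\frac{d(x-x')}{dt},
\]
so this term can be absorbed into a total derivative. Let $\Psi\doteq pp'\phi(x)\partial_pZ$, let $\Psi^\circ$ be its $t$-derivative along the free flow of both particles, and let
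\[
\Phi\doteq\{Z,K_1\}\one_{x<x'}+\big(\{Z,K_2\}+\Psi^\circ\big)\one_{x>x'},\qquad\tilde Z\doteq Z-\int\Psi\one_{x>x'}\dN'.
\]
The function $\Psi\one_{x>x'}$ vanishes when either particle is on $\I$, so reflections produce no boundary terms. The Vlasov equation then gives
\begin{equation}\label{Zt}
\frac{d\tilde Z}{dt}=-\int\Phi\dN'+O(\eps\mu_0).
\end{equation}
For two free trajectories with $z\ne z'$, the same computation gives $\{Z,K\}=\Phi-\frac d{dt}(\Psi\one_{x>x'})$. Hence $-\int_0^\pi\Phi\,dt=-\{Z,ll'G\}$, which is the $Z$-component of $l'J\nabla_1G(z,z')$.

Let $\bar z(t)$ be the average of $\tilde z$ over $[t-\pi,t]$. Since $\Phi$ and $\Psi$ are bounded, $z$ stays within $O(\eps)$ of $\bar z(t)$ on this interval. Integrate \eqref{Zt} over the interval, and replace each particle by the free trajectory with parameters $\bar z(t)$. This changes $\Phi$ by $O(\eps)$, unless $|x-x'|\lesssim\eps$ or one of the two particles is within time $O(\eps)$ of a reflection. The density of $d\mathcal N'$ with respect to $dx'$ is $O(\mu_0)$, so the exceptional set has $dt\dN'$-measure $O(\eps\mu_0)$. It includes all pairs with $\bar z=\bar z'$. This proves \eqref{pseudo}.

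On the $n$-th ingoing leg of the target ray, $t_n-t_{n-1}-\pi=\int(1-Ae^\psi)\,dt$, with integrand in $[0,1]$. The portion $u\in[\theta_1,\theta_*]$ lasts for time $O(\eps^9)$, by \eqref{kap}. On the remaining portion, no beam meets the cone $\{u=const\}$ outside the ray. Thus $\psi=O(\eps)$ there, and the beams contribute $O(\min\{1,\eps^8/x\})$ to $1-A$. Consequently
\[
t_n-t_{n-1}-\pi=\iint E_0^{-1}K\dN'dt+O(\eps^2),
\]
and the leg is within $O(\eps)$ of a free ray. The same replacement argument gives \eqref{raymap}. The initial leg likewise gives $\tau^0=\theta_*+O(\eps)$.

Finally, the left side of \eqref{raygain} equals $\int\big([2E_+'\phi/A]_{in}-[2E'_-\phi/A]_{out}\big)\dN'$. The crossings are uniformly transversal, and $E'_\pm\phi$ is Lipschitz along free trajectories, also across reflections. Hence \eqref{raygain} follows from Lemma \ref{lem:kernel}(iv).
\end{proof}

In particular, $t(u)=(1+O(\eps))u+O(1)$, and $s\le2L^{10}$ throughout.

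\subsection{Confinement of the shells and proof of (b)}

We drop the bars in \eqref{pseudo}. For the $i$-th shell, let $\langle\cdot\rangle$ denote the average with respect to $\nu/\nu_i$, in one or in two variables. Set
\[
z_c\doteq\langle z\rangle,\qquad\mathcal M_k\doteq\langle|z-z_c|^k\rangle,\qquad R\doteq L^{-20}.
\]
Initially $|z-z_c|\lesssim w$. In a further continuity argument, we assume that $|z-z_c|\le R$ on both shells, and that the values of $(\vartheta,\eta_1,\eta_2)$ at the two centres lie in a small fixed neighbourhood of the periodic orbit. Then the other shell contributes to \eqref{pseudo} a divergence free field $Y(z,s)$. This field and its $z$-derivatives are bounded and Lipschitz in $s$.

\medskip\noindent\emph{Step 1: An algebraic identity.} By Lemma \ref{lem:kernel}(ii), $Q\approx|\xi|$ and
\[
\sigma\partial_\sigma Q=2Q+(\xi^\tau\partial_{\xi^\tau}-\xi^\eta\partial_{\xi^\eta})Q .
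\]
Evaluate $Y$ and $DY$ at $z_c$, and $Q$ and $\sigma$ at $\eta_c$. With $\alpha\doteq Y^\eta\partial_\eta\log\sigma$, it follows that
\begin{equation}\label{alg}
Y^\eta\partial_\eta Q+(DY\,\xi)\cdot\nabla Q=2\alpha Q+B\xi\cdot\nabla Q,\qquad B\doteq DY+\alpha\,\mathrm{diag}(1,-1).
\end{equation}
The matrix $B$ is traceless. Hence $P\doteq\nu_i^{-1}JB$ is symmetric. It is Lipschitz in $s$, and $\nu_iP\xi\cdot J\nabla Q=B\xi\cdot\nabla Q$.

\medskip\noindent\emph{Step 2: The mean width.} Consider the internal energy
\[
\mathcal E\doteq G_0(\eta_c)-\langle G(z,z')\rangle=\langle Q(z-z')\rangle+O(\mathcal M_2).
\]
The chain rule for $G$ holds almost everywhere with our convention on the diagonal, since two Lipschitz paths have equal derivatives almost everywhere on the set where they meet. The field of the shell itself contributes nothing to $\frac d{ds}\langle G\rangle$, because $J$ is antisymmetric. It contributes nothing to $\dot\eta_c$, by symmetry and translation invariance. Thus $\dot\eta_c=Y^\eta+O(\mathcal M_2+\mu_0)$. Expanding the contribution of $Y$ by Lemma \ref{lem:kernel}(ii) and using \eqref{alg}, we get, with $\xi=z-z'$,
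\[
\dot{\mathcal E}=2\alpha\mathcal E+\langle B\xi\cdot\nabla Q(\xi)\rangle+O(\mathcal M_2+\mu_0).
\]
Up to a term independent of the particle and an error $O(|z-z_c|+\mathcal M_1+\mu_0)$, the velocity $\dot z$ is the average over $z'$ of $-\nu_iJ\nabla Q(z-z')$. Since $\nabla Q$ is odd, this gives the virial identity
\[
\frac d{ds}\big\langle P(z-z_c)\cdot(z-z_c)\big\rangle=-\langle B\xi\cdot\nabla Q(\xi)\rangle+O(\mathcal M_2+\mu_0).
\]
Now $\mathcal M_2\le R\mathcal M_1$. The modified energy
\[
\tilde{\mathcal E}\doteq\sigma^{-2}\big(\mathcal E+\langle P(z-z_c)\cdot(z-z_c)\rangle\big)\approx\mathcal M_1
\]
therefore satisfies $|d\tilde{\mathcal E}/ds|\lesssim R\tilde{\mathcal E}+\mu_0$. As $Rs\le1$ and $\mu_0s\le w$, we conclude that
\begin{equation}\label{width}
\mathcal M_1\lesssim w .
\end{equation}
Averaging \eqref{pseudo} and symmetrising the self-interaction now shows that the centres solve the first line of \eqref{ode} with an error $O(w)$.

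\medskip\noindent\emph{Step 3: The support.} For a single particle, let $\xi=z-z_c$ and
\[
\mathcal E_1(\xi;\eta_c)\doteq G_0(\eta_c)+\tfrac12G_0'(\eta_c)\xi^\eta-G(z_c+\xi,z_c)=Q(\xi)+O(|\xi|^2).
\]
Lemma \ref{lem:kernel}(ii) gives $|\nabla_1G(z,z')-\nabla_1G(z,z_c)|\lesssim|z'-z_c|/|\xi|$. So, by \eqref{width},
\[
\dot\xi=-\nu_iJ\nabla\mathcal E_1+DY\,\xi+O(|\xi|^2+w/|\xi|).
\]
The first term does not change $\mathcal E_1$. Using \eqref{alg} as before, we find
\[
\Big|\frac d{ds}\Big(\sigma^{-2}\big(\mathcal E_1+\tfrac12P\xi\cdot\xi\big)\Big)\Big|\lesssim|\xi|^2+\frac w{|\xi|}.
\]
The differentiated quantity is $\approx|\xi|$. While $R/L\le|\xi|\le R$, it changes by at most $CL^{10}L^{-39}\ll R/L$. Hence $|\xi|\lesssim R/L$ at all times, which improves the assumption on the support.

\medskip\noindent\emph{Step 4: The centres and the target ray.} Evaluated at the centres, $\mathcal H$ and $\mathcal P$ stay within $O(wL^{10})=o(1)$ of their values on the periodic orbit. Since $\dot\vartheta>0$ on that orbit, the implicit function theorem shows that the centres have $\eta_i$ within $o(1)$ of its value on the orbit at the same $\vartheta$. This closes the continuity argument and proves the first claim in (b).

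Interpolate the phases $\tau^n$ linearly in $s$, define $y$ using the centre of the first shell, and use $\vartheta$ as the time variable. By \eqref{raymap}, $y$ solves, with an error $o(1)$, the scalar periodic equation for $dy/d\vartheta$ obtained from \eqref{ode}. It starts within $o(1)$ of the solution of Proposition \ref{prop:orbit}, which is exponentially attracting by \eqref{attr}. It therefore stays within $o(1)$ of that solution. By \eqref{raygain}, the increment of $\Gamma_1$ between consecutive reflections is $-\eps(\partial_\tau\mathcal V+o(1))$, with $\partial_\tau\mathcal V$ evaluated on the periodic orbit at the current $\vartheta$. By \eqref{attr}, each increase of $\vartheta$ by $\pi$ raises $\Gamma_1$ by at least a fixed positive amount. This completes the proof of (b).

\subsection{The beams: proof of (d) and (c)}

\emph{Proof of (d).} Consider a particle of the $j$-th beam between two reflections, and let $\tilde\Xi\doteq\Xi\exp\int\varrho^*\kappa\,dv$. By \eqref{last}, $\tilde\Xi\approx\Xi$. By \eqref{geod}, (a) and \eqref{last},
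\begin{equation}\label{mono}
d\log\tilde\Xi\ge\frac{\kb\,du+\kappa\,dv}r .
\end{equation}
At a point where $\Xi=1$, we have $u,v\in J_j+\pi\mathbb Z$ and $x\approx l_jk_j$. Such a point lies in a central zone, where $\varrho^*=0$. So the particle turns only once, and $v-u\approx l_j$ when it does, by \eqref{xb}.

While the particle is ingoing, $dv=\Xi\kb\,du/\kappa$. Where $x\le\pi/4$, the bounds \eqref{kap}, \eqref{shell} and \eqref{mono} give $dv\lesssim l_j\tilde\Xi^{1/2}d\log\tilde\Xi$. Where $x\ge\pi/4$, we have $\Xi\lesssim(l_jk_j)^2$, and so $dv\lesssim l_j|dx|$. Thus $v$ varies by $O(l_j)$ during the ingoing phase. In the same way, $u$ varies by $O(l_j)$ during the outgoing phase. The total displacement is $O(n_*l_j)\ll\eps d_j$.

\medskip\noindent\emph{Proof of (c).} Between two visits to $\I$, a $j$-curve has an \emph{incoming part} $\{u\le\theta_j\}$, a part in $\mathcal Z_j$, and a \emph{departing part} $\{v\ge\theta_{j+1}\}$. We integrate \eqref{dE} over each.

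In $\mathcal Z_j$, $\log E$ changes by $O(L\mu_j[n])$. For a ray, this follows from \eqref{dens}, since the matter lies in $l_jk_j\lesssim x\lesssim d_jk_j$. For a particle, it follows from \eqref{dens} and \eqref{mono}, since $|\log\Xi|\lesssim L$ there.

By \eqref{radial}, $d\log E$ equals $\varrho_+\kb\,du$ on the incoming part and $-\varrho_-\kappa\,dv$ on the departing part, with an error $O(\rho^2L\phi)|dx|$ in the case of a particle. On the support of the beam, $|\log x|\le L^C$. So this error integrates to $O(\eps^8)$, and so does the contribution of the particles of the $j$-th beam which move in the same direction as the curve. Beams met in a corner also contribute $O(\eps^8)$.

The departing part crosses the beams $i>j$ near the axis, at $x\gtrsim k_{j+1}d_{j+1}$. They contribute
\[
\lesssim\sum_{i>j}\frac{\mu_ik_id_i}{k_{j+1}d_{j+1}}\lesssim\mu_{j+1}+L\rho .
\]
When $j=N$ and $u>u_\flat$, the term $\mu_{j+1}$ can be omitted, by \eqref{last}.

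It remains to treat the fields $f^{(i)}$ with $0\le i<j$ on the incoming part, and $f^{(0)}$ on the departing part. We compare their contributions with those along the target ray. On the support of $f^{(i)}$ in the strip $\{\theta_j\le v\le\theta_*\}$, we have
\begin{equation}\label{thin}
\frac{\kappa d_j}x\lesssim\eps^9,\qquad\int_{v=const}\frac{\kb\,du}x\lesssim1 .
\end{equation}
For $i=0$, this holds because $x\ge x_0$. For $i\ge1$, it holds because $u\in J_i$, so that $x\approx k_id_i$, $\kb\approx k_i$ and $\kappa\lesssim k_i$. Apply Stokes' theorem to $\varrho_+^{(i)}\kb\,du-\varrho_0^{(i)}\kappa\,dv$ in the region between the curve and the target ray, up to any given value of $u$. The form vanishes on $\I$. By \eqref{dens}, the right side of \eqref{cons} is $O(L\kappa\kb/x^2)$. By \eqref{thin}, both the bulk term and the $dv$-terms on the boundary are $O(L\eps^9)$. After summing over $i$, the integrals of $\varrho^{(i)}_+\kb\,du$ along the two curves agree up to $O(\eps^8)$. The second identity in \eqref{cons} gives the same conclusion for the shells on a complete departing part. On the final, possibly incomplete, legs of the two curves, the shells contribute $O(\mu_0)$.

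Summing over all passages, we obtain
\[
\big|\log(E/E|_{u=0})-\Gamma_j(u)\big|\lesssim L\sum_n\big(\mu_j[n]+\mu_{j+1}[n]\big)+L^{-1}+n_*\eps^8+\mu_0 .
\]
Here each sum extends over the passages completed by the beam in question, the term $L^{-1}$ accounts for an incomplete passage, and $\mu_{N+2}\doteq0$. By (e) and the hypothesis $\X\le L^{-2}$, the sums are $O(L^{-2})$. This proves (c), and completes the proof of Proposition \ref{prop:apriori}.\qed

\section{The choice of the amplitude}\label{sec:amp}

For $a\in[0,e^{-L^9}]$, we have $\X(0)\ll L^{-2}$. Let $U(a)$ be the first $u\le u_\dagger$ at which $\X=L^{-2}$, and let $U(a)=u_\dagger$ if there is none. By Proposition \ref{prop:apriori}, the solution is smooth on a strip extending beyond $u=U(a)$.

\begin{lem}\label{lem:shoot}
There exists an $a$ such that $U(a)=u_\dagger$ and $\frac12L^{-2}\le\X(u_\dagger)\le L^{-2}$.
\end{lem}

\begin{proof}
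We first prove continuous dependence on $a$, with constants that may depend on $\eps$ and $a$. Let $\tilde a\to a$, and mark the corresponding solutions with a tilde. We consider them for $u\le U(\tilde a)$, and the fixed solution on a compact strip slightly larger than $\{u\le U(a)\}$. By Proposition \ref{prop:apriori}, all the Vlasov fields are uniformly bounded and supported in one compact set in the variables $(x,p,l)$, on which $x,p,l>0$ and $\eta>1$. On this set, \eqref{bondi} gives
\[
\|\tilde m-m\|_{C^1_x}+\|\tilde\psi-\psi\|_{C^1_x}+\|\nabla_{x,p}(\tilde H-H)\|_\infty\le C\|\tilde f-f\|_\infty
\]
at each common time $t$. Along the reflected characteristics of $\tilde H$, the function $\tilde f^{(j)}$ is constant, while the fixed smooth function $f^{(j)}$ changes at a rate at most $C\|\nabla_{x,p}(\tilde H-H)\|_\infty$. By Gronwall's inequality, $\tilde f^{(j)}-f^{(j)}\to0$ uniformly.

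The solutions of $dx/dt=-\frac12Ae^\psi$ therefore converge uniformly. They determine both the function $t(u)$ and the target ray. Since $\kb\,du=\frac12e^\psi dt$ and, on outgoing legs, $\kappa\,dv=dx/A$, the integrals defining $\Gamma_1$ and $\gamma_j$ converge as well. Thus
\begin{equation}\label{cont}
\tilde\X-\X\to0\quad\text{uniformly on }[0,\min\{U(a),U(\tilde a)\}].
\end{equation}

Call $a$ \emph{small} if $\X(U(a))<\frac12L^{-2}$, and \emph{large} if $\X(U(a))=L^{-2}$. The value $0$ is small. The value $e^{-L^9}$ is large, since otherwise (b) would give $\mu_1(u_\dagger)\gtrsim\exp(cL^{10}-L^9)$. By \eqref{cont}, no value of one type is a limit of values of the other. Since the interval is connected, some $a$ is of neither type.
\end{proof}

We fix this value of $a$.

\begin{prop}\label{prop:cascade}
$\mu_{N+1}(u_\dagger)\approx L$.
\end{prop}

\begin{proof}
Recall that $\Gamma_j$ is constant on $[\theta_j,\theta_*)+n\pi$. The definitions and (e) give
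\begin{equation}\label{rec}
\mu_{j+1}[n]=\mu_j[n]\exp\big(2\gamma_j[n]-L^{-3}\big)\quad(j<N),\qquad\gamma_j[n]\approx\sum_{n'\le n}\mu_j[n'].
\end{equation}
By (b), we also have
\begin{equation}\label{almost}
\mu_j(u)\lesssim\mu_j(u')\qquad(u\le u').
\end{equation}
For $j\le N$, let $\Sigma_j\doteq\sum_{n\le n_*}\mu_j[n]\lesssim L^{-2}$ and $\Sigma'_j\doteq\Sigma_j-\mu_j[n_*]$.

\medskip\noindent\emph{Step 1: Every beam takes part.} Summing \eqref{rec} and using $\sum_n\mu_j[n]\sum_{n'\le n}\mu_j[n']\ge\frac12\Sigma_j^2$, we get
\[
e^{-L^{-3}}(1+c\Sigma_j)\Sigma_j\le\Sigma_{j+1}\le e^{-L^{-3}+C\Sigma_j}\Sigma_j .
\]
So $\Sigma_{j+1}\ge\Sigma_j$ if $\Sigma_j\gtrsim L^{-2}$, and $\Sigma_{j+1}\le\Sigma_j$ if $\Sigma_j\le L^{-4}$. The supremum $\X(u_\dagger)\ge\frac12L^{-2}$ is realised by some index $j$. If $j\le N$, then $\Sigma_j\gtrsim L^{-2}$ by \eqref{rec} and \eqref{almost}. If $j=N+1$, we use $\mu_{N+1}[n]\approx L^3\mu_N[n]$ for $n<n_*$. We conclude that
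\begin{equation}\label{dich}
\Sigma_N\gtrsim L^{-2}\qquad\text{or}\qquad\Sigma_N'\gtrsim L^{-5}.
\end{equation}
In both cases $\Sigma_N\gtrsim L^{-5}$, and hence $\Sigma_j\gtrsim L^{-5}$ for all $j\le N$.

\medskip\noindent\emph{Step 2: Concentration on the last passage.} Let $y_j\doteq\Sigma_j'/\mu_j[n_*]$. For $n<n_*$, (e) and \eqref{almost} give $\gamma_j[n_*]-\gamma_j[n]\gtrsim\sum_{n'\ge n}\mu_j[n']$. Therefore, by \eqref{rec},
\[
y_{j+1}\le\frac1{\mu_j[n_*]}\sum_{n<n_*}\mu_j[n]\Big(1-c\sum_{n\le n'\le n_*}\mu_j[n']\Big)\le y_j\big(1-\tfrac c2\Sigma_j\big).
\]
Since $y_1\lesssim n_*$, Step 1 yields $y_N\lesssim n_*\exp(-cNL^{-5})\ll\eps$. This rules out the second alternative in \eqref{dich} and shows that $\mu_N[n_*]\approx\Sigma_N\approx L^{-2}$. Finally, $\mu_{N+1}(u_\dagger)=L^3e^{2\gamma_N[n_*]}\mu_N[n_*]$.
\end{proof}

\section{Formation of a trapped sphere: proof of Theorem \ref{thm:main}(ii)}\label{sec:trap}

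Set $d\doteq d_{N+1}$, $k\doteq k_{N+1}(u_\dagger)$, $v_*\doteq\theta_*+n_*\pi$ and $v_1\doteq v_*-4d$. The only matter on $\{u=u_\dagger,\ v\le v_*\}$ is the last beam. It lies in $[v_*-3d,v_*-\frac12d]$ and has $E_-\approx1/k$. By Propositions \ref{prop:apriori} and \ref{prop:cascade},
\[
\kappa(u_\dagger,v)\approx k\ \text{ on }[v_1,v_*],\qquad M\doteq m(u_\dagger,v_*)\approx\frac{a_{N+1}d}k\approx Lkd,\qquad r(u_\dagger,v_1)\approx\frac{kd}\rho\ll1 .
\]
In the triangle $\{u_\dagger\le u\le v\le v_1\}$ the solution is AdS, and $r(\cdot,v_1)$ decreases to $0$. Define $u_1$ by $r(u_1,v_1)=M$. We solve the characteristic problem in the rectangle $[u_\dagger,u_1]\times[v_1,v_*]$.

The Raychaudhuri equation preserves $\partial_ur<0$. With $\hat E\doteq l^2/(4r^2E_-)$, so that $E_+=h\hat E$, we have
\begin{gather*}
-\partial_u\log\kappa=\frac{4|\partial_ur|}r\iint f\hat E\,d\hat E\,l\,dl,\qquad\varrho_0=\frac4r\iint f\hat E\,dE_-\,l\,dl,\\
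\partial_vm=2\kappa\iint f\,(E_-+h\hat E)\,dE_-\,l\,dl,\qquad\partial_vr=h\kappa ,
\end{gather*}
and $\kappa\,dv=(\hat E/E_-)|\partial_ur|\,du$ along particles. These identities hold regardless of the sign of $h$. So does the first equation in \eqref{geod}, with $-\partial_u\log\kappa$ in place of $\varrho_+\kb$.

On a past subset of the rectangle, assume that
\[
\tfrac12\le\frac{r(u,v)}{r(u,v_1)}\le2,\qquad|h|\le L,
\]
and that $\log E_-$ has changed by at most $1$ along every particle since $u=u_\dagger$. Then $\hat E/E_-\lesssim(\rho kd/r)^2\lesssim\rho^2$. Since $f\le a_{N+1}l_{N+1}^{-2}$ and $a_{N+1}\approx Lk^2$, we get
\[
|\partial_u\log\kappa|\lesssim L\rho^4|\partial_u\log r|,\qquad\varrho_0\lesssim\frac{L\rho^2}r,\qquad|\partial_vm|\lesssim L\kappa .
\]
As $\log r$ varies by $O(L)$, it follows in turn that $\kappa\approx k$, $|m|\lesssim M$, $|h|\lesssim1$ and
\begin{equation}\label{rclose}
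|r(u,v)-r(u,v_1)|\lesssim kd\approx M/L .
\end{equation}
Along a particle, $|dr|\approx|\partial_ur|\,du$. Hence
\[
\int\kappa\,dv\lesssim\int_{M/2}^\infty\frac{(\rho kd)^2}{r^2}\,dr\lesssim\rho^2kd,
\]
and \eqref{geod} shows that $\log E_-$ changes by $O(\rho)$. All three assumptions are improved. By Proposition \ref{prop:WP}(iii), the solution exists on the whole rectangle.

Each particle moves by $O(\rho^2d)$ in $v$, so none reaches $v=v_*$. Therefore $m(u_1,v_*)=M$, and by \eqref{rclose}
\[
h(u_1,v_*)=1+O(M^2)-\frac2{1+O(L^{-1})}<0 .
\]
The domain $\{u<u_\dagger\}\cup\{u<u_1,\ v<v_*\}$ has an achronal future boundary. The solution on it is thus a development of our data, and is contained in the maximal one. Its spheres near $(u_1,v_*)$ are trapped. Their ingoing cones leave $\I$ before $u=u_\flat$, and $t(u_\flat)\le4L^{10}/\eps$ by Proposition \ref{prop:apriori}(b). This proves Theorem \ref{thm:main}, and hence Theorem \ref{thm:intro}.\qed

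\appendix
\section{The interaction of two null geodesics in AdS}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:kernel}]
Along a free trajectory, $p=E_0(1-\omega)$ and $dt=(1-\omega)\,dT$. Hence $G=\eta\eta'W$, where
\[
W=\oint(1-\omega)^2\phi(x)\,dT=\oint(1+\omega^2)\phi(x)\,dT .
\]
The integrals run over one period of the \emph{outer envelope} of the two trajectories, and they agree because $\omega\phi\,dT=\phi\,dx$ is exact. By \eqref{free}, $d\omega/dT=(1-\omega^2)\cot x$. So $(1+\omega^2)\phi$ has the primitive
\[
\Pi\doteq2\artanh\omega-\omega(1+\sin^2x),
\]
which is increasing in $\omega$. Thus $W$ is minus the sum of the jumps of $\Pi$ along the envelope. The two reflections give the jumps $-W_0(\beta)$ and $-W_0(\beta')$. At a crossing, the envelope passes to the trajectory with the larger $\omega$.

Let $\zeta\doteq\beta e^{i\tau}$, so that $\cos x=|\mathrm{Re}(\zeta e^{-iT})|$. For $\tau\ne\tau'$ there are two crossings in each period, at the zeros of $\mathrm{Re}((\zeta\mp\zeta')e^{-iT})$. Put
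\[
D\doteq|\zeta-\zeta'|,\qquad\hat D\doteq\big(D^2-\mathrm{Im}(\zeta\bar\zeta')^2\big)^{1/2}.
\]
We have $\hat D>0$ when $\zeta\ne\zeta'$. At the crossing corresponding to $\zeta-\zeta'$,
\begin{equation}\label{cross}
\cos x=\frac{|\mathrm{Im}(\zeta\bar\zeta')|}D,\qquad\sin x=\frac{\hat D}D,\qquad|\omega-\omega'|=\frac{D^2}{\hat D}.
\end{equation}
By \eqref{free}, $\sinh|\artanh\omega-\artanh\omega'|=\eta\eta'\hat D$ there. The jump of $\Pi$ is therefore
\[
\mathcal J(\zeta,\zeta')\doteq2\arsinh(\eta\eta'\hat D)-\hat D-D^2/\hat D,
\]
and
\begin{equation}\label{W}
W=W_0(\beta)+W_0(\beta')-\mathcal J(\zeta,\zeta')-\mathcal J(\zeta,-\zeta').
\end{equation}
This extends to $\tau=\tau'$ by continuity. For $z=z'$, the envelope is a single trajectory and $W=W_0(\beta)$. Since $d\beta/d\eta=(\eta^3\beta)^{-1}$, (i) follows.

Near the diagonal, all terms of \eqref{W} other than $\mathcal J(\zeta,\zeta')$ add up to a smooth function which is even in $\xi$. The functions $D^2$ and $\hat D^2$ are also smooth and even. With $X=\xi^\eta/\sigma$, $Y=\sigma\xi^\tau$ and coefficients evaluated at $\bar\eta$,
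\[
D^2=\eta^{-4}X^2+\eta^{-2}Y^2+O(|\xi|^4),\qquad\hat D^2=\eta^{-2}(X^2+Y^2)+O(|\xi|^4).
\]
The leading term of $\mathcal J(\zeta,\zeta')$ is that of $(2\eta^2-1)\hat D-D^2/\hat D$, namely $\beta^2q(X,Y)$. This gives (ii).

By \eqref{W}, $W-W_0(\beta')$ is smooth and even in $\zeta'$ near $\zeta'=0$. It equals the integral of $(1+\omega^2)\phi(x)-(1+\omega'^2)\phi(x')$ over the interval on which $x>x'$. This interval surrounds the reflection time $T_0$ of the first trajectory. On it, to leading order, $\cos x=\beta|T-T_0|$, $\omega^2=\beta^2$, $\omega'=0$ and $\cos x'=b\doteq\beta'|\sin(\tau-\tau')|$. The leading term of the integral is thus
\[
2\int_0^{b/\beta}\big((1+\beta^2)\beta^3T^3-b^3\big)\,dT=-\frac{3-\beta^2}{2\beta}\,b^4 ,
\]
which proves (iii).

Finally, let the first trajectory be a radial ray, so that $|\zeta|=1$ and $V=\eta'W>0$. Let $y=\tau-\tau'$. For $y=0$ the ray is never the outer trajectory, so $W=W_0(\beta')$. When the first trajectory is translated by $d\tau$, each crossing time moves by $\omega\,d\tau/(\omega-\omega')$. Differentiating the envelope integral therefore gives
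\[
\partial_\tau W=\sum_{\text{crossings}}\mathrm{sgn}(\omega-\omega')(1-\omega\omega')\phi=[(1-\omega')\phi]_{out}-[(1+\omega')\phi]_{in}.
\]
This is the last claim in (iv). For $0<y<\pi$, the ingoing crossing corresponds to $\zeta-\zeta'$ and the outgoing one to $\zeta+\zeta'$, with $\hat D=1\mp\beta'\cos y$. By \eqref{cross},
\[
\partial_\tau W=\frac{\beta'^3\sin^3y}{(1+\beta'\cos y)^2}-\frac{\beta'^3\sin^3y}{(1-\beta'\cos y)^2}=-\frac{4\beta'^4\sin^3y\cos y}{(1-\beta'^2\cos^2y)^2}.
\]
Integrating in $y$ completes the proof.
\end{proof}

\end{document}
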